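\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Ball}{Ball}
\DeclareMathOperator{\drop}{drop}
\DeclareMathOperator{\poly}{poly}

\title{Constant-Factor Approximations for Fair and Capacitated $k$-Median}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In $(r,b)$-fair $k$-median, each input point is red or blue, and the two colors must be within a ratio $r/b$ of each other in every cluster. Backurs et al.\ gave a near-linear time $O_{r,b}(d\log n)$-approximation for $n$ points in $\R^d$ and asked for a constant factor. We lose only a factor $O(r^2)$ over unconstrained $k$-median, in any dimension, using $O(n)+\widetilde O(dk^{1+\eps})$ additional time for any fixed $\eps>0$.

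We then remove the dependence on $r$ when the balance requirement is as strict as the input allows. For any number of colors, we give a polynomial-time approximation with an absolute constant factor in which every cluster has exactly the color proportions of the input. The main tool is a constant-factor algorithm for finding the nearest integer vector in earth mover's distance. It also yields a constant-factor approximation for uniform capacitated $k$-median that violates neither the capacities nor the number of centers. The best previous factor for that problem was $O(\log k)$.
\end{abstract}

\section{Introduction}

Decisions are often applied to whole clusters, so it matters who ends up in each of them. Chierichetti et al.~\cite{CKLV} formalized this concern by coloring the points and requiring every cluster to contain comparable numbers of each color. Their algorithm for the $k$-median objective takes super-quadratic time. Backurs et al.~\cite{BIOSVW} reduced the time to near-linear for Euclidean inputs by embedding the points into a random tree. The embedding costs a factor $d\log n$, and they asked whether a constant factor is possible at this speed. One may also ask whether the factor has to grow with the balance parameters. This paper addresses both questions.

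We first fix notation. A \emph{clustering} of a set $P$ of $n$ points chooses at most $k$ centers from $P$ and assigns every point to one of them. Its cost is the sum of the distances from the points to their centers. Let $1\le b\le r\le n$ be coprime integers. A set with $R$ red and $B$ blue points is \emph{$(r,b)$-fair} if $bR\le rB$ and $bB\le rR$. A clustering is fair if all its clusters are, and we assume that $P$ itself is fair.

As in \cite{BIOSVW}, Euclidean inputs have aspect ratio $\poly(n)$, and $T(n,d,k)$ is the running time of an $\alpha$-approximation for unconstrained $k$-median, which returns the centers and the assignment. The main theorem of \cite{BIOSVW} gives the factor $O(r^8d\log n+r\alpha)$ in time $T(n,d,k)+O(dn\log n)$. Our first result eliminates $d$ and $n$ from the factor.

\begin{theorem}\label{thm:fast}
For every fixed $\eps>0$ there is a randomized algorithm that, given $P\subseteq\R^d$ and $(r,b)$, runs in time $T(n,d,k)+O(n)+\widetilde O(dk^{1+\eps})$ and with high probability returns an $O(r^2\alpha/\sqrt\eps)$-approximate $(r,b)$-fair clustering. For fixed $d$, the factor is $O(r^2\alpha)$ and the last term of the running time is $\widetilde O(k^{1+o(1)})$.
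\end{theorem}

Here $\widetilde O$ hides factors polylogarithmic in $n$. For $k\le n^{1-\eps}$ the additional time is $O(dn)$, so the theorem answers the question of \cite{BIOSVW} in that range.

Now allow $\ell$ colors, and call a cluster \emph{proportional} if every color has the same share in it as in $P$. If the ratio of two colors in $P$ is exactly $r:b$, then the proportional clusterings are precisely the $(r,b)$-fair ones.

\begin{theorem}\label{thm:prop}
An $O(\alpha)$-approximate proportional clustering of $P\subseteq\R^d$ can be computed in time $T(n,d,k)+O(n)+\poly(d,k,\ell,\log n)$. The constant in the approximation factor is absolute. In an arbitrary metric, an $O(1)$-approximation can be computed in polynomial time.
\end{theorem}

The known obstacle to such results is \emph{uniform capacitated $k$-median}, in which at most $k$ facilities are opened and each serves at most $u$ clients. An approximation for two-color fair $k$-median with arbitrary $r$ gives essentially the same factor for the soft-capacitated form of this problem \cite{BCFJMV}. Our method removes this obstacle.

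\begin{theorem}\label{thm:ckm}
Uniform capacitated $k$-median has a deterministic polynomial-time $O(1)$-approximation that opens at most $k$ facilities and respects all capacities.
\end{theorem}

\paragraph{Related work.}
Chierichetti et al.~\cite{CKLV} obtain the factor $O(r)$ for $b=1$. For general parameters, the best polynomial-time factor without violations has been $O(\log k)$. It is due to Dai, Makarychev and Vakilian~\cite{DMV} for a fixed number of colors, and to Vakilian~\cite{Vak} for pairwise fairness with any number of colors. Both use tree embeddings. Constant factors are known with an additive violation of fairness \cite{BCFN,BGKKRSS}, and in time exponential in $k$ \cite{BFS}. For proportional clustering, they are known for $k$-center \cite{RS}, and for $k$-median when all color classes have the same size \cite{BFLS}.

For uniform capacitated $k$-median, the best factor has also been $O(\log k)$ \cite{ABMMW}, and a constant factor has been a long-standing open problem \cite{Li,Vak}. Constant factors are known with $(1+\eps)k$ facilities \cite{Li}, or with capacities $(1+\eps)u$ \cite{DemL,DaiL}.

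\paragraph{Settings of $(r,b)$ and what remains open.}
Ideally one would have an absolute constant factor, for all $(r,b)$ and all inputs, in near-linear time. We do not prove this. If $P$ is strictly more balanced than $(r,b)$ requires, our factor is $O(r^2)$, which is constant only for fixed $r$. For $k$ close to $n$, the time in Theorem~\ref{thm:fast} is $n^{1+\eps}$ rather than $\widetilde O(n)$. The constants in Theorems~\ref{thm:prop} and~\ref{thm:ckm} are very large, and we make no claim about their use in practice.

\paragraph{Our techniques.}
Following \cite{BCFN,BGKKRSS,DMV}, we compute unconstrained centers and then repair the color counts at these centers. For Theorem~\ref{thm:fast}, two minimum-cost flows give a fractional repair, which we round along their support.

A proportional repair amounts to rounding a vector to a nearby integer vector in earth mover's distance. We show how to halve the cost of any rounding that is far from optimal. The first step contracts a short forest, after which the remaining flow is as cheap as the optimum. It uses density radii in the style of Mettu and Plaxton~\cite{MP}, and the prize-collecting clustering of Bateni, Hajiaghayi and Marx~\cite{BHM,Bat}. The second step shortens this forest repeatedly. Rounding to a finer grid along the forest produces a fractional forest of about a third of its length, and the Goemans--Williamson algorithm~\cite{GW} loses only a factor of two.

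Capacitated instances also have unused capacity, whose position is unknown. We use the rounding algorithm to find a cheap solution with only a constant amount of unused capacity in each small ball. From there, local search succeeds. Its analysis adapts the nearest-center mapping of \cite{AGKMMP,GT}. The last few facilities are closed by reverse greedy as in \cite{AGGN}, which we analyze with a counting argument of Li~\cite{Li}.

\section{Preliminaries}

\paragraph{Transport norm.}
Let $(V,\dist)$ be a finite metric space, with zero distances allowed. For $w\in\R^V$ write $w(S)=\sum_{v\in S}w_v$. Let $\|w\|$ be the minimum cost of a flow in the complete graph on $V$ with net outflow $w$. It is infinite unless $w(V)=0$. By duality, $\|w\|=\sup\langle\psi,w\rangle$ over all $1$-Lipschitz functions $\psi$.

For an edge set $B$, let $\len(B)$ be its total length, and let $\|w\|_{/B}$ be the norm after contracting each component of $B$. In the dual, this restricts $\psi$ to be constant on components. Isolated vertices count as components. Balls are closed. For $s(V)\in\Z$ put
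\[
\opt(s)=\min_{y\in\Z^V}\|s-y\|.
\]
The integrality of minimum-cost flows gives the following.

\begin{lemma}\label{lem:box}
Given $y\in\Z^V$ and $x\in\R^V$ with $x(V)=y(V)$, one can compute $y'\in\Z^V$ with $\lfloor x\rfloor\le y'\le\lceil x\rceil$ and $\|y-y'\|\le\|y-x\|$.
\end{lemma}

\paragraph{Forests.}
We use two known results. For completeness, Appendix~\ref{app} proves the first in the form we need.

\begin{lemma}[Prize-collecting clustering \cite{BHM,Bat}]\label{lem:pc}
Given a graph with edge lengths and vertex potentials $\phi\ge0$, one can compute in polynomial time a forest $B$ with $\len(B)\le2\phi(V)$ and the following property. For every subgraph $H$ there is a vertex set $Q$ with $\phi(Q)\le\len(H)$, such that any two vertices outside $Q$ that are connected in $H$ are also connected in $B$.
\end{lemma}

A forest \emph{supports} $s$ if $s(C)\in\Z$ for each of its components $C$. When $s(V)\in\Z$, the indicator of $s(S)\notin\Z$ is a proper function in the sense of \cite{GW}. Their theorem then reads as follows.

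\begin{lemma}[\cite{GW}]\label{lem:gw}
One can compute in polynomial time a forest that supports $s$ and has length at most $2\sum_ex_e\len(e)$ for every $x\ge0$ that puts total weight at least $1$ on the edges leaving each set $S$ with $s(S)\notin\Z$.
\end{lemma}

\paragraph{Spanners and flows.}
For fixed $\eps>0$ and $k$ of our input points, an $O(1/\sqrt\eps)$-spanner with $\widetilde O(k^{1+\eps})$ edges can be built with high probability in time $\widetilde O(dk^{1+\eps})$ \cite{HIS,AI}. For fixed $d$, a $2$-spanner with $O(k)$ edges takes time $O(k\log k)$ \cite{CK}. An integral minimum-cost flow on $m$ edges, with integer data bounded by $\poly(n)$, takes time $\widetilde O(m^{1+o(1)})$ \cite{CKLPPS}. Rounding Euclidean lengths up to multiples of the smallest one gives such data and loses a factor of at most $2$.

\section{High-level Description of the Fair Clustering Algorithms}

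\paragraph{Preprocessing phase: choosing the centers.}
Run the $\alpha$-approximation. Let $V$ be its set of centers, and let $x^j_v$ count the points of color $j$ assigned to $v$. A \emph{repair} is a family of vectors $\tilde x^j\in\Z_{\ge0}^V$ whose counts at each center satisfy the fairness requirement. Empty clusters are allowed. The cost of a repair is $\sum_j\|x^j-\tilde x^j\|$. Let $\Delta$ be the least cost of a repair, and $\OPT$ the least cost of a fair clustering.

We have $\Delta\le(2\alpha+2)\OPT$ by a standard argument \cite{BCFN,DMV}. Send each optimal cluster, as a whole, to the point of $V$ nearest to its center $o$. Unions of fair sets are fair. A point $p$ that was assigned to $v$ moves by at most $2\dist(v,o)\le2\dist(v,p)+2\dist(p,o)$. Summing over $p$ gives the bound.

\paragraph{Phase 1: computing a repair.}
For $(r,b)$-fairness we use the following.

\begin{theorem}\label{thm:repair}
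Suppose that $V$ carries the shortest-path metric of a graph with $m$ edges. An $(r,b)$-fair repair of cost at most $3(r+b)^2\Delta$ can be computed with two minimum-cost flows and $O(m)$ additional time.
\end{theorem}

\begin{proof}
If $r=b=1$, set both new count vectors equal to the old red vector. This costs at most $\Delta$ by the triangle inequality. So let $r>b$. For counts $(R,B)$ put $u_1=rR-bB$ and $u_2=rB-bR$. The counts are fair exactly when $u_1,u_2\ge0$, and
\[
(R,B)=\xi_1\,(r,b)+\xi_2\,(b,r),\qquad \xi_i=u_i/(r^2-b^2).
\]
For $i=1,2$, compute a cheapest integral flow that makes $u_i$ nonnegative at every center. Moving one point transfers $r$ units of one $u_i$ and $b$ units of the other. Hence the two flows together cost at most $(r+b)\Delta$. One unit of $u_i$ corresponds to $1/(r-b)\le1$ points, so the flows give a fractional repair of cost at most $(r+b)\Delta$.

Since the flows are integral, a spanning forest of the union of their supports has length at most $(r+b)\Delta$. Root each tree and process it bottom-up. Each non-root vertex keeps the integer parts of its current $\xi_1$ and $\xi_2$, and passes the fractional parts to its parent. Each edge carries fewer than $2(r+b)$ points, so this costs at most $2(r+b)^2\Delta$.

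All $\xi_i$ remain nonnegative, and the non-root vertices end with integer counts. So does each root, because the totals of its tree have never changed.
\end{proof}

For proportional clustering we use the next theorem, which is proved in Section~\ref{sec:round}.

\begin{theorem}[Rounding]\label{thm:round}
Given a finite metric and a rational vector $s$ with $s(V)\in\Z$, one can compute $y\in\Z^V$ with $\lfloor s\rfloor\le y\le\lceil s\rceil$ and $\|s-y\|=O(\opt(s))$, in time polynomial in the length of the input.
\end{theorem}

\paragraph{Phase 2: moving the points.}
For each color, compute an integral minimum-cost flow from the old counts to the new ones. The flow is acyclic. Visit the centers in topological order and pass points along the outgoing edges. Store the points at a center as a balanced tree of index intervals, so that each edge needs one split and one concatenation. On $m$ edges this takes time $\widetilde O(m)$ per color, plus $O(n)$ in total. A repair of cost $\Delta'$ thus becomes a fair clustering of cost at most $\alpha\OPT+\Delta'$.

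\begin{proof}[Proof of Theorem~\ref{thm:fast}]
Build a spanner on $V$ with parameter $\eps/2$, or a $2$-spanner if $d$ is fixed. This increases $\Delta$ by at most the stretch. Run Theorem~\ref{thm:repair} and Phase~2 on the spanner. They use four minimum-cost flows in total.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prop}]
Divide the sizes of the color classes by their greatest common divisor to obtain $q_1,\dots,q_\ell$, and let $q=\sum_jq_j$. The repairs are exactly the families $\tilde x^j=q_jy$ with $y\in\Z_{\ge0}^V$. Let $y^*$ give an optimal repair, and put $s=\frac1q\sum_jx^j$. Then $q\|s-y^*\|\le\Delta$. Theorem~\ref{thm:round} returns $y\ge0$ with $q\|s-y\|=O(\Delta)$. Therefore
\[
\sum_j\|x^j-q_jy\|\le\Delta+q\|y^*-y\|=O(\Delta).
\]
Now apply Phase~2. In a general metric, start from any constant-factor $k$-median algorithm, such as \cite{AGKMMP}.
\end{proof}

\section{Rounding in the Transport Norm}\label{sec:round}

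In this section we identify points at distance zero. Theorem~\ref{thm:round} follows from two lemmas.

\begin{lemma}\label{lem:buy}
There is an absolute constant $C$ such that, given $w$ with $w(V)=0$, one can compute in polynomial time a forest $B$ with $\len(B)\le C\|w\|$ and $\|w\|_{/B}\le C\opt(w)$.
\end{lemma}

\begin{lemma}\label{lem:shrink}
For every $\delta>0$ there is a constant $C_\delta$ such that, given $s$ and a forest $B$ supporting $s$, one can compute in polynomial time $y\in\Z^V$ with $\|s-y\|\le\delta\len(B)+C_\delta\opt(s)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
Maintain an integer vector $y$ with $y(V)=s(V)$, and put $w=s-y$. Note that $\opt(w)=\opt(s)$. Take $B$ from Lemma~\ref{lem:buy}. An optimal flow in the contracted space moves $w$, at cost at most $C\opt(s)$, to a vector $w'$ that sums to zero on each component of $B$. So $B$ supports $w'$, and $\opt(w')\le(C+1)\opt(s)$.

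Lemma~\ref{lem:shrink}, applied to $w'$ with $\delta=1/(2C)$, gives an integer vector $y'$ with
\[
\|s-(y+y')\|\le\tfrac12\|s-y\|+O(\opt(s)).
\]
Replace $y$ by $y+y'$ as long as the cost is positive and drops by a factor $3/4$. This happens polynomially many times, and at the end $\|s-y\|=O(\opt(s))$. Lemma~\ref{lem:box} then puts $y$ between $\lfloor s\rfloor$ and $\lceil s\rceil$, at most doubling the cost.
\end{proof}

\subsection{Description of Step 1: Contracting a Short Forest}

Let $K=\|w\|$. It suffices to make a small amount of progress.

\begin{claim}\label{clm:weak}
One can compute a forest $B$ with $\len(B)=O(K)$ and $\|w\|_{/B}\le0.9995K+3\opt(w)$.
\end{claim}

To deduce Lemma~\ref{lem:buy}, contract $B$ and repeat as long as the norm is positive and drops by a factor $0.9999$. Contraction does not increase $\opt(w)$, so the final norm is $O(\opt(w))$. The lengths of the forests form a geometric series.

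\begin{proof}[Proof of Claim~\ref{clm:weak}]
We use constants $L\ll A\ll M$, each sufficiently large in terms of the previous one. Regard each edge of the complete graph on $V$ as a line segment. In this proof, balls are taken in the resulting space. Let $h$ be an optimal flow for $w$. Spread its cost uniformly along its edges to obtain a measure $\mu$ of total mass $K$.

\emph{The algorithm.}
Let $d_{\min}$ be the smallest distance in $V$. Go through the powers of two $t$ between $d_{\min}/8$ and $\diam V$ in increasing order, and for each $t$ go through all $v\in V$. If the unclaimed part of $\Ball(v,t)$ has measure at least $t/A$, create a \emph{hub} $i$ with center $c_i=v$ and radius $t_i=t$. The hub claims that part, whose measure we call $m_i$. The unclaimed part of an edge is always a segment, so this takes polynomial time. We have $\sum_im_i\le K$ and $t_i\le Am_i$. Moreover, for all $v$ and $t$ considered,
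\begin{equation}\label{eq:thin}
\mu\bigl(\text{the part of $\Ball(v,t)$ not claimed by hubs of radius at most $t$}\bigr)<t/A.
\end{equation}
Give each vertex $v$ the potential $M\sum_{i:c_i=v}m_i$, and take $B$ from Lemma~\ref{lem:pc}. Then $\len(B)\le2MK$.

Fix a $1$-Lipschitz function $\psi$ that is constant on the components of $B$, and extend it linearly along edges. We must bound $\langle\psi,w\rangle$.

\emph{Decomposing $h$ into walks.}
Let $z$ be an integer vector, and $f$ a flow for $z-w$, such that $f$ has cost $\opt(w)\le K$. An integral optimal flow for $z$ costs at most $2K$. Let $F$ be a spanning forest of its support. Then $\len(F)\le2K$, and $z$ sums to zero on each component of $F$.

Contract these components, give each the potential $L$ times its length, and apply Lemma~\ref{lem:pc}. Adding the resulting edges to $F$ gives a forest $F'$ with $\len(F')\le6LK$. We call the components of $F'$ \emph{classes}.

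Keep the edges of $h$ and $f$ separate. With the components of $F$ contracted, they form a circulation, which we decompose into weighted simple cycles, possibly loops. Apply the property in Lemma~\ref{lem:pc} to one cycle. The components in $Q$ have total length at most $1/L$ times that of the cycle, and all other components on the cycle lie in one class. In each component of $Q$ on the cycle, join the entry and exit vertices by a direct edge. The cycle now consists of walks in $V$, each with both ends in the same class.

Call the edges of $f$ and the direct edges \emph{foreign}. Their total weighted length $\nu$ is at most $\opt(w)+2K/L$. For a walk $W$ from $p$ to $p'$, let $\omega_W$ be its weight and put $\drop(W)=\psi(p)-\psi(p')$. Then
\begin{equation}\label{eq:drop}
\langle\psi,w\rangle\le\nu+\sum_W\omega_W\drop(W),\qquad\sum_W\omega_W\len(W)=K+\nu.
\end{equation}

\emph{Anchoring the classes.}
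Say that hub $i$ is \emph{near} class $\kappa$ if $t_i\le\diam\kappa$ and $\dist(c_i,\kappa)\le17t_i$. Take a spanning forest of the bipartite graph of near pairs. Realize each of its edges by a shortest edge from $c_i$ to $\kappa$, and add these edges to $F'$ to obtain $H$. Such an edge has length at most $17\min\{t_i,\len(\kappa)\}$. Charging the edges of the spanning forest to distinct endpoints gives
\[
\len(H)\le18\len(F')+17AK.
\]
Apply the property of $B$ to $H$. Call a hub \emph{bad} if its center lies in the resulting set $Q$, and \emph{good} otherwise. The bad hubs claim measure at most $\len(H)/M$. The centers of all good hubs near one class are connected in $B$, so they have the same value of $\psi$.

For a vertex $p$ of a class $\kappa$, define
\[
\tau(p)=\min\bigl(\{\diam\kappa\}\cup\{\dist(p,c_i):i\text{ is good and near }\kappa\}\bigr).
\]
This function is $1$-Lipschitz on $\kappa$, and
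\begin{equation}\label{eq:anchor}
|\psi(p)-\psi(p')|\le\tau(p)+\tau(p')\qquad\text{for }p,p'\in\kappa.
\end{equation}

In each class, choose a maximal set of vertices $q$ with $\tau(q)>0$ whose balls $\Ball(q,\tau(q)/100)$ are disjoint. Each such ball contains length at least $\tau(q)/100$ of the tree of that class. Hence $\sum_q\tau(q)\le100\len(F')$, where the sum is over all chosen vertices.

Let $t(q)$ be the power of two in $(\tau(q)/8,\tau(q)/4]$. It is one of the radii considered, because $\tau(q)\ge d_{\min}$. Let $Z$ consist of everything claimed by bad hubs, together with the sets in \eqref{eq:thin} for all pairs $(q,t(q))$. Then
\begin{equation}\label{eq:Z}
\mu(Z)\le\frac{25\len(F')}{A}+\frac{\len(H)}{M}\le\Bigl(\frac{150L}{A}+\frac{108L+17A}{M}\Bigr)K.
\end{equation}

\emph{Steep walks.}
Let $e(W)$ be the length of the part of $W$ that is foreign or lies in $Z$. Suppose that $W$ has length $l$ and $\drop(W)>0.999\,l$. We show that $e(W)\ge l/50$.

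Let $\kappa$ be the class containing the ends of $W$. By \eqref{eq:anchor}, one end $p$ has $\tau(p)\ge0.49\,l$. By maximality, some chosen $q\in\kappa$ has $\dist(p,q)\le(\tau(p)+\tau(q))/100$. The Lipschitz property then gives $\dist(p,q)\le\tau(q)/49$ and $\tau(q)\ge0.48\,l$. So the piece $I$ of $W$ of length $l/25$ at the end $p$ lies in $\Ball(q,t(q))$.

A point of $I\setminus Z$ is therefore claimed by a good hub $i$ with $t_i\le t(q)$. Since $\dist(q,c_i)\le2t(q)<\tau(q)$, this hub is not near $\kappa$. As $t_i\le\diam\kappa$, we obtain
\[
17t_i<\dist(c_i,p)\le l/25+t_i,\qquad\text{so}\qquad t_i<l/400.
\]

Let $J\subseteq\R$ be the union of the intervals $[\psi(c_i)-t_i,\psi(c_i)+t_i]$ over the hubs with $t_i<l/400$ whose balls meet $W$. We have shown that $\psi$ maps $I\setminus Z$ into $J$. Choose a subfamily of these intervals that has union $J$ and covers no point more than twice. Its radii sum to at most $|J|$. Join the center of each of its hubs to a vertex of $W$ by an edge of length at most $t_i$. With $W$, these edges form a connected graph of length at most $l+|J|$.

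Apply the property of $B$ to this graph. The hubs of the subfamily centered in the resulting set $Q$ have total radius at most $A(l+|J|)/M$. The other hubs of the subfamily share one value of $\psi$. Hence
\[
|J|\le l/200+2A(l+|J|)/M,
\]
which gives $|J|\le0.008\,l$ for $M\ge1000A$.

The part of $W$ on which $\psi\notin J$ has length at least $\drop(W)-|J|$. Thus $I\setminus Z$ has length at most $l-\drop(W)+|J|\le0.009\,l$. Since $I$ has length $0.04\,l$, it follows that $e(W)\ge l/50$.

\emph{Summation.}
Every walk now satisfies $\drop(W)\le0.999\len(W)+e(W)/20$. Also $\sum_W\omega_We(W)\le\nu+\mu(Z)$. By \eqref{eq:drop},
\[
\langle\psi,w\rangle\le0.999K+3\nu+\mu(Z)\le0.999K+3\opt(w)+6K/L+\mu(Z).
\]
By \eqref{eq:Z} and the choice of $L\ll A\ll M$, the last two terms total at most $0.0005K$.
\end{proof}

\subsection{Description of Step 2: Shortening the Forest}

\begin{proof}[Proof of Lemma~\ref{lem:shrink}]
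Write $|x|_\Z$ for the distance from $x$ to the nearest integer. For an edge $e$ of $B$, let $S_e$ be one of the two parts into which $e$ splits its tree. Given a positive integer $q$, push along each $e$ the least amount that makes $s(S_e)$ a multiple of $1/q$. This produces $s'\in\frac1q\Z^V$ with
\[
q\|s-s'\|\le\sum_{e\in B}\len(e)\,|q\,s(S_e)|_\Z.
\]
Every real $x$ satisfies $2|x|_\Z+|2x|_\Z\le1$. So for any positive integer $Q$, one of $q\in\{Q,2Q\}$ makes the right side at most $\len(B)/3$. Use that $q$.

An optimal rounding of $s'$ sends flow at least $1/q$ across every cut $S$ with $s'(S)\notin\Z$. By Lemma~\ref{lem:gw}, we find a forest $B'$ that supports $s'$ and has length at most $2q\opt(s')$. Since $\opt(s')\le\opt(s)+\|s-s'\|$, we get
\begin{equation}\label{eq:step}
\|s-s'\|\le\frac{\len(B)}{3Q},\qquad\len(B')\le\tfrac23\len(B)+4Q\opt(s).
\end{equation}

Repeat this step $L$ times, using $Q=32^{L-i}$ in step $i$. Let $s_i$ be the vector and $W_i$ the length of the forest after step $i$, with $s_0=s$ and $W_0=\len(B)$. We have $\opt(s_{i-1})\le\opt(s)+\sum_{j<i}\|s_j-s_{j-1}\|$. So \eqref{eq:step} gives
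\[
W_i\le\tfrac23W_{i-1}+\tfrac43\sum_{1\le j<i}32^{j-i}W_{j-1}+4\cdot32^L\opt(s).
\]
Since $\frac23+\frac43\cdot\frac1{23}<\frac34$, induction yields
\[
W_i\le(3/4)^iW_0+16\cdot32^L\opt(s).
\]
Finally, round $s_L$ along its forest with $q=1$. The total cost is at most
\[
\frac{W_L}2+\sum_{i=1}^L\frac{32^{i-L}W_{i-1}}3=O\bigl((3/4)^L\len(B)+32^L\opt(s)\bigr).
\]
Take $L$ large enough in terms of $\delta$.
\end{proof}

\section{Uniform Capacitated $k$-Median}

By Li~\cite[Theorem 1.2]{Li}, we lose only a constant factor by assuming that facilities are opened at the client locations $V$, and that several may share a location. With $n$ clients, we may assume $k,u\le n$.

We may also assume that distances are integers between $1$ and $n^3$. To see this, guess the longest connection $\theta$ in an optimal solution, and replace each distance $x$ by $\min\{\lceil nx/\theta\rceil,n^3\}$. The new optimum is at most $2n^2$, so for large $n$ a constant-factor solution uses no truncated distance. The rounding loses a factor of at most $2$.

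Let $s_v$ be the number of clients at $v$ divided by $u$, so $s(V)\le k$. For $y\in\Z^V$ write $|y|=y(V)$, and define
\[
D(w)=\min_{\zeta\ge0}\|w-\zeta\|,\qquad c(y)=D(y-s),\qquad\OPT=\min_{y\in\Z^V,\ |y|\le k}c(y).
\]
The function $D$ is nonincreasing and satisfies $D(w)\le D(w')+\|w-w'\|$. For $y\ge0$, the value $u\,c(y)$ is the connection cost with $y_v$ facilities at $v$.

A \emph{state} is a pair $(y,\zeta)$ with $y\in\Z^V$ and $\zeta\ge0$. Its \emph{cost} is $\|y-s-\zeta\|$, and $\zeta$ is its \emph{slack}. We allow negative entries in $y$. They can be removed at the end by Lemma~\ref{lem:box} with $x=s+\zeta$, which at most doubles the cost. All flows and slacks computed below are multiples of $1/u$. We assume $\OPT>0$, since otherwise $\lceil s\rceil$ is optimal.

The next lemma is proved in Appendix~\ref{app}. Here $e_v$ is the unit vector at $v$.

\begin{lemma}[Exchange]\label{lem:ex}
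Let $z\in\Z^V$ with $j=|z|\ge1$, and let $D(w-z)<\infty$. There is $Z\in\Z_{\ge0}^V$ with $|Z|=j$ and $D(w-Z)\le D(w)+2D(w-z)$. Moreover, some $v$ satisfies $D(w-e_v)\le D(w)+2D(w-z)/j$.
\end{lemma}

\paragraph{The price of a facility.}
Let $\Lambda^*$ be the smaller of $\diam V$ and $\min_{|y|<k}c(y)/(k-|y|)$. It lies between $1/(uk)$ and $n^3$. By trying all powers of two, we may assume that we know $\Lambda$ with $\Lambda\le\Lambda^*<2\Lambda$. Then
\begin{align}
c(y)&\ge\Lambda(k-|y|)&&\text{for all }y\in\Z^V,\label{eq:lower}\\
\min_vc(y-e_v)-c(y)&\le\min\{2\OPT/i,\ 4\Lambda\}&&\text{if }|y|=k+i,\ i\ge1.\label{eq:close}
\end{align}
The first bound in \eqref{eq:close} is Lemma~\ref{lem:ex} applied against an optimal solution. For the second, note that a facility can always be closed at cost at most $\diam V$, because the slack is at least $1$. If $\Lambda^*<\diam V$, apply Lemma~\ref{lem:ex} against the vector that attains $\Lambda^*$ instead.

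The algorithm improves a given solution using the following two lemmas.

\begin{lemma}[Sparse slack]\label{lem:sparse}
Let $\eps>0$. Given a solution of cost $K$ with at most $k$ facilities, one can compute in polynomial time a state $(\hat y,\sigma)$ of cost $O(\OPT+\eps K)$, such that $\sigma(\Ball(v,\Lambda/16))\le1/\eps+2$ for all $v$. The hidden constant does not depend on $\eps$.
\end{lemma}

\begin{lemma}[Local search]\label{lem:ls}
For every positive integer $N$ there is $\gamma\in(0,1)$ with the following property. Suppose that $\sigma\ge0$ satisfies $\sigma(\Ball(v,\rho))\le N$ for all $v$. Put $\lambda=\gamma\rho$ and $G(Y)=D(\sigma-Y)$. One can compute in polynomial time $Y\in\Z_{\ge0}^V$ such that, for every $Y^*\in\Z_{\ge0}^V$,
\[
G(Y)\le10\,G(Y^*)+3\lambda(|Y|-|Y^*|)^+\qquad\text{and}\qquad\lambda(|Y^*|-|Y|)\le2\,G(Y^*).
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:ckm}]
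Suppose that we have a solution of cost $K$. Put $E=\OPT+\eps K$ and take $(\hat y,\sigma)$ from Lemma~\ref{lem:sparse}. Until $\eps$ is fixed below, all hidden constants are independent of it. If $|\hat y|\le k$, then $\hat y$ is the new solution.

Otherwise, let $y^*$ be optimal with $|y^*|=k$. We have $D(\sigma)=0$ and $D(\sigma-\hat y+y^*)=O(E)$. So Lemma~\ref{lem:ex} gives $Y^*\ge0$ with $|Y^*|=|\hat y|-k$ and $G(Y^*)=O(E)$.

Apply Lemma~\ref{lem:ls} with $\rho=\Lambda/16$ and $N=\lceil1/\eps\rceil+2$, and put $y'=\hat y-Y$. By \eqref{eq:lower},
\[
c(y')\le G(Y)+O(E)\le O(E)+3\lambda(k-|y'|)^+\le O(E)+\tfrac3{16}c(y').
\]
Thus $c(y')=O(E)$. The second inequality of Lemma~\ref{lem:ls} shows that $j=(|y'|-k)^+$ satisfies $\lambda j=O(E)$.

Close $j$ facilities greedily. By \eqref{eq:close}, the cost increases by at most
\[
\sum_{i=1}^j\sqrt{8\Lambda\OPT/i}\le2\sqrt{8\Lambda\OPT\,j}\le\lambda j+8(\Lambda/\lambda)\OPT.
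\]
The ratio $\Lambda/\lambda$ depends only on $\eps$. So the new solution has at most $k$ facilities and costs at most $C_0\eps K+C_\eps\OPT$, where $C_0$ is absolute. Fix $\eps=1/(2C_0)$. Starting from any solution with $k$ facilities, $O(\log n)$ rounds bring the cost down to $O(\OPT)$.
\end{proof}

\subsection{Making the Slack Sparse}

\begin{proof}[Proof of Lemma~\ref{lem:sparse}]
Put $R=\Lambda/2$ and $E=\OPT+\eps K$.

\emph{Stage 1: saturation.}
Take a state of cost $\beta$ with $|y|\le k$. While some ball of radius $R$ holds a unit of slack, remove that unit and lower $y$ by one at the center of the ball. After $j$ steps, the cost is at most $\beta+jR$. By \eqref{eq:lower} it is at least $2jR$, so it stays at most $2\beta$.

Apply this to the given solution to obtain $(y^0,\zeta^0)$, with an optimal flow $h^0$. For the analysis, apply it also to an optimal solution to obtain $(y^*,\zeta^*)$. Both states have slack less than $1$ in every ball of radius $R$.

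\emph{Stage 2: pricing the slack.}
Let $\mu(v)$ be the cost of the edges of $h^0$ incident to $v$, so $\mu(V)\le4K$. Define $p(v)=\eps\,\mu(\Ball(v,R))$. Exchanging the order of summation gives
\[
\langle p,\zeta^*\rangle=\eps\sum_v\mu(v)\,\zeta^*(\Ball(v,R))\le4\eps K.
\]
Add a new point, joined to each $v$ by an edge of length $p(v)$, and take the shortest-path metric. Extend every vector to the new point so that it sums to zero. The resulting norm is
\[
\|w\|'=\min_\xi\Bigl(\|w-\xi\|+\sum_vp(v)|\xi_v|\Bigr).
\]
For integer $w$, the minimum is attained by an integer $\xi$.

Since $\|y^*-s\|'=O(E)$, Theorem~\ref{thm:round} finds an integer vector $y^1\ge0$ with $\|y^1-s\|'=O(E)$. Hence $\|y^*-y^1\|'=O(E)$. If $Z$ is the positive part of the corresponding integer $\xi$, then
\begin{equation}\label{eq:cfl}
c(y^1+Z)+\langle p,Z\rangle=O(E).
\end{equation}
Minimizing the left side over $Z\in\Z_{\ge0}^V$ is, after scaling by $u$, an instance of capacitated facility location. The demands are $(s-y^1)^+$, there are free facilities with capacities $(y^1-s)^+$, and each $v$ has $k$ facilities of capacity $1$ and opening cost $p(v)$. That problem has a polynomial-time constant-factor approximation for arbitrary hard capacities \cite{PTW}. So we can find $Z$ satisfying \eqref{eq:cfl}. Let $(y^2,\zeta^2)$ be a cheapest state with $y^2=y^1+Z$, and let $h^2$ be its flow.

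Let $p'(v)\le p(v)$ be the distance from $v$ to the new point. It is $1$-Lipschitz, so
\[
\langle p',\zeta^2\rangle\le c(y^2)+\|y^1-s\|'+\langle p,Z\rangle=O(E).
\]
If $\dist(v,v')\le R/2$, then $\Ball(v',R)\supseteq\Ball(v,R/2)$. Therefore
\[
p'(v)\ge\min\{R/2,\ \eps\,\mu(\Ball(v,R/2))\}.
\]
Delete from $\zeta^2$ its entries at the points where this minimum equals $R/2$, and call the result $\zeta'$. The deleted entries total $O(E/R)$, and
\begin{equation}\label{eq:fubini}
\sum_v\mu(v)\,\zeta'(\Ball(v,R/2))=\sum_v\zeta'(v)\,\mu(\Ball(v,R/2))=O(E/\eps).
\end{equation}

\emph{Stage 3: restoring the old solution where slack is dense.}
Let $X=\{v:\zeta'(\Ball(v,R/8))>1/\eps\}$, and let $S_\theta$ be the set of points within distance $\theta$ of $X$. Every $v\in S_{R/4}$ has $\zeta'(\Ball(v,R/2))>1/\eps$. So \eqref{eq:fubini} gives $\mu(S_{R/4})=O(E)$. In particular, the edges of $h^0$ that touch $S_{R/4}$ cost $O(E)$.

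An edge crosses the boundary of $S_\theta$ only for $\theta$ in an interval no longer than the edge. By averaging, there is $\theta\in[R/8,R/4]$ such that $h^0$ and $h^2$ carry a total amount $O(E/R)$ across the boundary of $S=S_\theta$.

Use $(y^0,\zeta^0)$ and the edges of $h^0$ inside $S$. Use $(y^2,\zeta')$ and the edges of $h^2$ outside $S$. Drop all crossing edges. This gives a pair $(y,\zeta)$ and a flow of cost $O(E)$ that routes $y-s-\zeta-\xi$, for an error vector $\xi$ with $\sum_v|\xi_v|=O(E/R)$.

Take a maximal set of points with pairwise distances greater than $R$. Move each entry of $\xi$ to the nearest point of this set, at total cost $O(E)$. At a point that receives the signed amount $x$, subtract $\lfloor x\rfloor$ from $y$ and add $x-\lfloor x\rfloor$ to $\zeta$. The result is a state $(\hat y,\sigma)$ of cost $O(E)$.

Consider a ball of radius $R/8=\Lambda/16$. It gets less than $1$ unit of slack from $\zeta^0$, and less than $1$ from the last step. If its center is in $X$, it lies in $S$ and gets nothing from $\zeta'$. Otherwise it gets at most $1/\eps$ from $\zeta'$.
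\end{proof}

\subsection{Local Search on Sparse Slack}

\begin{proof}[Proof of Lemma~\ref{lem:ls}]
Let $\delta$ be a small absolute constant, and set
\[
\rho_0=(\delta/4)^{4N}\rho/2,\qquad\lambda=\delta\rho_0/(64N).
\]
Starting from $Y=0$, decrease $G(Y)-\lambda|Y|$ by adding and removing at most $8N$ units at a time, for as long as possible. The objective takes polynomially many values, so this takes polynomial time. At the end, adding any unit raises $G$ by at least $\lambda$. Lemma~\ref{lem:ex}, with $w=\sigma-Y$ and $z=Y^*-Y$, then gives the second inequality. We prove the first. Write $K=G(Y)$ and $K^*=G(Y^*)$, and assume that $K^*$ is finite.

\emph{Stars.}
In an optimal transport for $G(Y)$, each unit of $Y$ draws one unit from the supply $\sigma$. Call this a \emph{star}. Every star of $Y$ costs at most $\lambda$, since otherwise removing it would improve the objective. Define the stars of $Y^*$ in the same way. Split the supply into pieces $q$, each with at most one owner $a(q)$ in $Y$ and at most one owner $o(q)$ in $Y^*$.

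Delete from $Y^*$ every star of cost greater than $\lambda$. Also delete every star for which pieces with $\dist(q,a(q))\ge\rho_0/2$ make up more than $1/(32N)$ of its supply. This deletes at most
\[
K^*/\lambda+64NK/\rho_0=(K^*+\delta K)/\lambda
\]
stars. Let $Y'$ be what remains. From now on, $o(q)$ refers to $Y'$. For small $\delta$, it suffices to prove
\begin{equation}\label{eq:goal}
K\le5K^*+2\lambda(|Y|-|Y'|)+O(\delta)(K+K^*).
\end{equation}

\emph{Groups.}
Each star of $Y$ or $Y'$ draws at least half of its supply from within distance $2\lambda\le\rho/2$. So a ball of radius $\rho/2$ contains at most $4N$ of these stars. Around each star, one of the $4N$ annuli between consecutive radii $\rho_0(4/\delta)^i$, for $0\le i\le4N$, therefore contains no star. The stars inside that annulus form a set $\Gamma$ whose distance from all other stars is at least $\max\{\rho_0,\diam(\Gamma)/\delta\}$.

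Two such sets are nested or disjoint, because each is farther from its complement than its diameter. The maximal ones partition the stars into \emph{groups} of size at most $4N$. Put $\Delta_\Gamma=Y'(\Gamma)-Y(\Gamma)$, and call $\Gamma$ \emph{positive} or \emph{negative} according to the sign of $\Delta_\Gamma$. If positive groups exist, map each negative group $\Gamma$ to a nearest positive group $\pi(\Gamma)$.

\emph{Chains.}
View a piece $q$ that has an owner as an arc from the group of $a(q)$ to the group of $o(q)$. If $a(q)$ is missing, the arc starts at a source $\top$. If $o(q)$ is missing, it ends at a sink $\bot$. The arc has \emph{length} $\dist(q,o(q))+\dist(q,a(q))$ and \emph{change} $\dist(q,o(q))-\dist(q,a(q))$, where missing owners contribute zero. All sums below are weighted by the amounts of the pieces.

An arc is \emph{crossing} if it joins two different groups. Such an arc has length at least $\rho_0$, and at least $\diam(\Gamma)/\delta$ for each of its two groups $\Gamma$. One of its owners is at distance at least $\rho_0/2$ from the piece. By the deletions, the crossing arcs that enter any one group have total amount at most
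\[
4N\Bigl(\frac{2\lambda}{\rho_0}+\frac1{32N}\Bigr)\le\frac14.
\]

The net inflow at $\Gamma$ is $\Delta_\Gamma$. Decompose the arcs into \emph{chains}: simple cycles, including loops, and simple paths from $\top$ or a negative group to $\bot$ or a positive group. A chain is \emph{long} if it has a crossing arc. Otherwise it is \emph{local} to its only group. The single-arc chains from $\top$ to a positive group $\Gamma$ have total amount at least $\Delta_\Gamma-1/4\ge3/4$.

\emph{Tests.}
A test \emph{switches} some groups, replacing their stars from $Y$ by their stars from $Y'$. It \emph{activates} the local chains of these groups, and some long chains. Activated pieces are delivered to $o(q)$, and all other pieces to $a(q)$. Suppose that every group receives at least as much supply as it now has stars. Then we can fill all stars by moving supply within groups.

A star in a group $\Gamma$ lacks only pieces of long chains. These are unactivated pieces if $\Gamma$ is switched, and activated pieces otherwise. Each such chain has a crossing arc at $\Gamma$, so refilling costs at most $\delta$ times the length of that arc. In each family of tests below, every group is switched at most once and every chain is activated at most twice. All refilling in a family therefore costs $O(\delta)(K+K^*)$.

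We use four kinds of test.
\begin{enumerate}
\item[(a)] Switch nothing, and activate all long chains that do not start at a negative group.
\item[(b)] Switch a group with $\Delta_\Gamma\le0$, and activate all paths that start at it.
\item[(c)] Switch a positive group, but omit one of its new stars. Its local chains supply all but at most $1/4$ of what it would need without the omission, so this is feasible.
\item[(d)] Switch a positive group $\Gamma$ that has at most one preimage under $\pi$, together with that preimage. Activate all paths that end at $\Gamma$ or start at the preimage.
\end{enumerate}

In (d), an activated path may start at another negative group $\Gamma'$, and leave it short of supply. Such paths have total amount at most $1/4$. Since $\pi(\Gamma')\ne\Gamma$, the single-arc chains from $\top$ to $\pi(\Gamma')$ are unused. We compensate $\Gamma'$ with a proportional fraction of them.

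These chains have amount at least $3/4$ and cost at most $4N\lambda$, so bringing them to $\pi(\Gamma')$ costs at most $\delta\rho_0$ per unit. If the path has length $l$, then $l\ge\rho_0$ and
\[
\dist(\Gamma',\pi(\Gamma'))\le\dist(\Gamma',\Gamma)\le(1+\delta)l.
\]
So the compensation costs $(1+O(\delta))l$ per unit. The change of the path plus its length is $2\sum_q\dist(q,o(q))$. Up to the $O(\delta)$ errors, any path ending at $\Gamma$ thus contributes at most twice its cost in $Y'$, including its compensation.

\emph{Summation.}
By local optimality, a test that adds a net number $j$ of stars raises the cost by at least $\lambda j$. Let $n_0$, $n_1$ and $n_2$ count the positive groups with no preimage, one preimage, and at least two preimages.

The first family consists of (a), of (d) for all positive groups with at most one preimage, of (c) for the other positive groups, and of (b) for all remaining groups. It counts the change of every chain once, for a total of at most $K^*-K$. The further activations in (d) contribute at most $2K^*$. Hence
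\begin{equation}\label{eq:fam1}
\lambda(|Y'|-|Y|-n_2)\le3K^*-K+O(\delta)(K+K^*).
\end{equation}

The second family consists of (d) for the positive groups with no preimage, and of (c) for the other positive groups. It activates each chain at most once. With $\Sigma=\sum_{\Delta_\Gamma>0}(\Delta_\Gamma-1)$, it gives
\begin{equation}\label{eq:fam2}
\lambda(n_0+\Sigma)\le2K^*+O(\delta)(K+K^*).
\end{equation}

Finally, counting negative groups gives
\[
n_1+2n_2\le\sum_{\Delta_\Gamma<0}|\Delta_\Gamma|=n_0+n_1+n_2+\Sigma+|Y|-|Y'|.
\]
So $n_2\le n_0+\Sigma+|Y|-|Y'|$. Together with \eqref{eq:fam1} and \eqref{eq:fam2}, this proves \eqref{eq:goal}.
\end{proof}

\appendix
\section{Missing Proofs}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:pc}]
We follow \cite{BHM,Bat}. Start with singleton components. A component is \emph{active} while it contains a vertex with unspent potential. Every active component $S$ increases a variable $y_S$ at unit rate, paying with the potential of one such vertex. When the variables of the sets crossed by an edge between two components sum to its length, add the edge and merge the components. When all potential is spent, repeatedly delete any edge that is the only remaining edge leaving a set that was once an inactive component. Let $B$ be the result.

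Contract the components present at any one time. The remaining edges of $B$ form a forest in which no inactive component is a leaf. So the active components have average degree at most $2$. Integrating over time gives $\len(B)\le2\sum_Sy_S=2\phi(V)$.

Given $H$, let $Q$ be the set of vertices $v$ such that $H$ crosses every set for which $v$ paid. The variables of the sets crossed by any edge sum to at most its length, so $\phi(Q)\le\len(H)$.

Let $v,v'\notin Q$ be connected in $H$. Each of them paid for a set that $H$ does not cross, and this set contains both. Hence both still had unspent potential when they first entered a common component. So no inactive component ever separated them. If an edge of the path between them were deleted, the first such edge would be the only edge leaving an inactive set, and that set would separate them. The path therefore survives in $B$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:ex}]
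Put $\beta=D(w-z)$. Choose $\zeta^*\ge0$ such that $w'=z+\zeta^*$ satisfies $\|w-w'\|=\beta$. Take a basic optimal solution of the linear program for $D(w')$, with slack $\zeta$. As in \cite{Li}, each component $C$ of the support of its flow contains at most one vertex with positive slack. Since $\zeta(C)=w'(C)\ge z(C)$ and $z(C)$ is an integer, $\sum_{v\in C}\lfloor\zeta_v\rfloor\ge z(C)$.

We can therefore choose an integer vector $Z$ with $0\le Z\le\zeta$ and $|Z|=j$. Then
\[
D(w-Z)\le\beta+D(w'-Z)\le\beta+D(w')\le2\beta+D(w).
\]

For the second statement, duality gives $D(w)=\max\langle\psi,-w\rangle$ over nonnegative $1$-Lipschitz $\psi$. Let $x,x'\ge0$, and let $\psi$ and $\psi'$ be optimal for $w-x$ and $w-x'$. Using $\min(\psi,\psi')$ for $w$ and $\max(\psi,\psi')$ for $w-x-x'$ shows that
\[
D(w-x)+D(w-x')\le D(w)+D(w-x-x').
\]
By induction, $\sum_vZ_v\,(D(w-e_v)-D(w))\le D(w-Z)-D(w)\le2\beta$. So one of the $j$ units of $Z$ contributes at most $2\beta/j$.
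\end{proof}

\end{document}
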